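\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Assumption}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\def\A{\mathbb{A}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\W{\mathbb{W}}
\def\Y{\mathbb{Y}}
\def\M{\mathcal{M}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\title{Polynomial-Time Algorithms for Markov Decision Processes with Incomplete Information and Majorized Transition Probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies how much computation is needed to control a partially observed discrete-time stochastic system. The state and observation spaces are Borel, there are $A$ actions, and the transition probability has a density bounded by a constant $C$ with respect to a reference probability measure that can be sampled. We give a randomized algorithm that estimates the optimal cost over $T$ steps within $\eps$, and executes an $\eps$-optimal policy, in $(ACT/\eps)^{O(C+\log A)}$ operations. For fixed $A$ and $C$ this is polynomial in both the horizon and the accuracy. No continuity, mixing, observability, or filter stability is assumed, and for Partially Observable Markov Decision Processes (POMDPs) the density bound is needed only for the hidden dynamics. Under the randomized Exponential Time Hypothesis the exponent is nearly optimal in $C$ and in $A$. Controllers with polynomially many memory states do not suffice for these models. The method also gives a polynomial-time algorithm for observable POMDPs with a fixed number of actions, for which a quasipolynomial algorithm was known.
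\end{abstract}

\section{Introduction}\label{S1}

A controller that sees only a part of the state of a system can base its decisions on the posterior distribution of the remaining part. \AA str\"om~\cite{As} for finite models, and Rhenius~\cite{Rh} and Yushkevich~\cite{Yu} for Borel models, showed that nothing else is needed. The problem is equivalent to a Markov Decision Process (MDP) whose states are these distributions, called beliefs. Feinberg, Kasyanov, and Zgurovsky~\cite{FKZ22}, extending \cite{FKZ16,KSY}, proved that this reduction preserves semi-uniform Feller continuity. They deduced the existence of optimal policies and the convergence of value iterations. These iterations run on a space of probability measures, and the existence theory does not say whether they can be carried out at a reasonable cost. That is the question considered here.

When the state is observed, the answer is classical. MDPs with Lipschitz transition densities on a cube of fixed dimension are solvable in time polynomial in the horizon $T$ and in the inverse accuracy $1/\eps$; see Chow and Tsitsiklis~\cite{CT} and Rust~\cite{Ru}. With incomplete information, finite models are already hard to solve \cite{PT} and to approximate \cite{LGM}. The algorithms with guarantees fall into three groups.

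\emph{Grids in the belief space} \cite{Lo,SYL} have size exponential in the number of hidden states. After a continuous state space is discretized, this size is exponential in a power of $T/\eps$. Hsu, Lee, and Rong~\cite{HLR} showed that it is enough to cover the reachable beliefs. \emph{Sampled search trees} \cite{KMN,Lim} are insensitive to the size of the state space, but grow exponentially in $T$. Their multilevel version \cite{BJKK} is polynomial in $1/\eps$ for a fixed discount factor, with a degree that grows as this factor tends to one. \emph{Finite windows of observations} \cite{KY22,GMR} avoid the exponential dependence on $T$ if the filter forgets its initial condition, which is derived from mixing or from observability. Golowich, Moitra, and Rohatgi~\cite{GMR} obtained a quasipolynomial algorithm in this way. Approximation results for long-run averages also use contraction or Doeblin conditions \cite{DKY,CLSZ}. See \cite{KY24} for a survey.

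This paper proves that a bounded transition density is enough for a polynomial bound. We consider Markov Decision Processes with Incomplete Information (MDPIIs) with Borel state and observation spaces, $A$ actions, and bounded costs. The only structural assumption is that the transition probability is majorized by $C$ times a probability measure that does not depend on the current state. Theorem~\ref{th:main} solves such problems in
\[
(ACT/\eps)^{O(C+\log A)}
\]
operations. Thus $C$ takes the place that the number of hidden states has in the grid bound. The model may have absorbing sets, it may mix arbitrarily slowly, and its filter may be unstable. The theorem covers every system $w_{t+1}=f(w_t,a_t)+\eta_t$ with a bounded Borel function $f$ and nondegenerate Gaussian noise, or bounded noise with a bounded density. The observation channel is arbitrary, provided that the posterior distribution for a single observation can be sampled. To our knowledge, no bound that is subexponential in a power of $T/\eps$ was known for this class of models.

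Theorem~\ref{th:lower} shows that the result is nearly sharp. Under the randomized Exponential Time Hypothesis, the exponent cannot be $o(C/\log C)$, and the problem is not polynomial if the number of actions is unrestricted. In addition, and unconditionally, $\eps$-optimal finite-state controllers can need superpolynomially many states when $A=C=2$. So no method whose output is a table of such a controller can achieve the bound of Theorem~\ref{th:main}. Our exponents are large, and we make no claim that the algorithm is practical.

The proof has three steps. Section~\ref{S3} hides the true state among $n-1$ random decoys and shows that revealing this set is worth $O(T^2/\sqrt n)$ to the controller, uniformly over policies. The construction is the embedded hidden Markov model of Neal, Beal, and Roweis~\cite{NBR}, who used it for sampling. Section~\ref{S4} shows that the last $h$ steps and $O(C)$ real numbers determine the belief up to an error exponentially small in $h$. This replaces filter stability. It is proved by contraction of volumes, an idea used by Douady and Oesterl\'e~\cite{DO} to bound dimensions of attractors. Since there are too many sequences of $h$ observations to enumerate, Section~\ref{S5} runs value iteration in blocks of $h$ steps and uses the same few sampled sequences for all beliefs. It combines multilevel estimation of nested expectations \cite{Gi,BJKK,SW} with the sharing of samples used in \cite{Ru,BG}.

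Section~\ref{S2} describes the model. Section~\ref{S6} contains the main theorem, its corollaries for Partially Observable Markov Decision Processes (POMDPs), and the lower bounds. The longer proofs are collected in Appendix~\ref{app}.

\section{Model Description}\label{S2}

We use the model and terminology of \cite{FKZ22}. An MDPII is a tuple $(\W\times\Y,\A,P,c)$ in which
\begin{itemize}
\item[(i)] $\W$ and $\Y$ are Borel subsets of Polish spaces, containing the unobservable and the observable component of the state respectively;
\item[(ii)] $\A$ is a finite set of $A\ge2$ actions;
\item[(iii)] $P(dw',dy'|w,y,a)$ is a stochastic kernel on $\W\times\Y$ given $\W\times\Y\times\A$;
\item[(iv)] $c:\W\times\Y\times\A\to[0,1]$ is a Borel cost function.
\end{itemize}
The initial observation $y_0$ and the distribution $z_0$ of $w_0$ given $y_0$ are fixed. At epoch $t$ a policy $\pi$ chooses $a_t$ from $y_0,a_0,\ldots,y_t$, and $(w_{t+1},y_{t+1})$ is drawn from $P(\,\cdot\,|w_t,y_t,a_t)$. A policy may use and remember independent random numbers; this does not change the optimal value. For $T\ge 1$ and a discount factor $\alpha\in[0,1]$ put
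\[
v_T^\pi:=\E^\pi\sum_{t=0}^{T-1}\alpha^tc(w_t,y_t,a_t),\qquad v_T:=\inf_\pi v_T^\pi .
\]
If $\alpha<1$, we also allow $T=\infty$.

\begin{Assumption}\label{AssM}
There are a number $C\ge1$, probability measures $\mu(\,\cdot\,|a)$ on $\W\times\Y$, $a\in\A$, and a Borel function $p$ with values in $[0,C]$ such that
\[
P(dw',dy'|w,y,a)=p(w',y'|w,y,a)\,\mu(dw',dy'|a).
\]
\end{Assumption}

We call such a kernel $P$ \emph{majorized}. The density $p$ may vanish, and $\mu$ need not be a product measure. If $\W$ has $m$ points and $P$ does not depend on $y$, then the assumption holds with $C=m$ and with $\mu$ equal to the average of $P$ over $w$. If $\W$ and $\Y$ are compact and $P$ has a continuous density with respect to a finite measure, then $P$ is both majorized and semi-uniform Feller.

Write $\mu(dw,dy|a)=\nu(dw|a,y)\lambda(dy|a)$. The following count as one \emph{operation} each: drawing a point from $z_0$, from $\lambda(\,\cdot\,|a)$, or from $\nu(\,\cdot\,|a,y)$; evaluating $p$ or $c$; an arithmetic operation or a comparison of real numbers; and an access to memory. The algorithm uses the model in no other way. Remark~\ref{rem:bits} deals with bit complexity.

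\begin{definition}\label{def:solve}
A randomized algorithm \emph{solves} the MDPII with accuracy $\eps\in(0,1]$ in a given time if, within this number of operations, it
\begin{itemize}
\item[{\rm(i)}] computes a number $\hat v$ with $\E|\hat v-v_T|\le\eps$;
\item[{\rm(ii)}] computes online, as the observations arrive, the actions of a policy $\pi$ with $v_T^\pi\le v_T+\eps$.
\end{itemize}
\end{definition}

Vectors in $\R^n$ are rows, $\|\cdot\|$ is the $\ell^1$ norm, and $|\cdot|$ is the Euclidean norm. For $u\in\R^n$ we write $[u]:=u^+/\|u^+\|$, where $u^+$ is the positive part of $u$. If $u^+=0$, then $[u]$ is the uniform distribution $\bar z$. We shall use the inequality
\begin{equation}\label{eq:norm}
\|u\|\,\big\|[u]-[\tilde u]\big\|\le2\|u-\tilde u^+\|\le 2\|u-\tilde u\|,\qquad u\ge0,\quad\tilde u\in\R^n .
\end{equation}
Constants in $O(\cdot)$ are absolute unless stated otherwise.

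\section{Reduction to MDPIIs with Finitely Many Unobservable States}\label{S3}

Let Assumption~\ref{AssM} hold, and fix an integer $n\ge 1$. A \emph{signal} is a point $\xi=(y,w^1,\ldots,w^n)$ of $\Xi:=\Y\times\W^n$. Define probability measures on $\Xi$ and $n\times n$ matrices by
\[
\Lambda(d\xi|a):=\lambda(dy|a)\prod_{i=1}^n\nu(dw^i|a,y),\qquad
K(\xi,a,\xi')_{ij}:=\frac1n\,p(w'^{j},y'|w^i,y,a).
\]
For all $\xi$, $a$, and $i$,
\begin{equation}\label{eq:K}
0\le K(\xi,a,\xi')_{ij}\le\frac Cn,\qquad \int_\Xi\sum_{j=1}^nK(\xi,a,\xi')_{ij}\,\Lambda(d\xi'|a)=1 .
\end{equation}
Let $\M_n$ be the MDPII with unobservable states $i\in\{1,\ldots,n\}$, observations $\xi\in\Xi$, transition probability $K(\xi,a,\xi')_{ij}\Lambda(d\xi'|a)$, and cost $c(w^i,y,a)$. Its initial observation consists of $y_0$ and $n$ independent points drawn from $z_0$, and its initial belief is $\bar z$. Denote by $\bar v_T^\pi$ and $\bar v_T$ the cost of a policy and the optimal value in $\M_n$, both averaged over the initial observation.

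The model $\M_n$ can be realized as follows. Run the original system. At epoch $t$ draw $n-1$ independent points from $\nu(\,\cdot\,|a_{t-1},y_t)$, or from $z_0$ if $t=0$, and insert $w_t$ among them at a uniformly random position. We call $y_t$ together with these $n$ points a \emph{planted} signal. The position and the signal have exactly the law of the state of $\M_n$. In an \emph{unplanted} signal all $n$ points are drawn in this way, and $w_t$ is not inserted. A controller of the original system can generate unplanted signals itself. For a policy $\pi$ in $\M_n$, let $\hat\pi$ be the policy in the original model that applies $\pi$ to unplanted signals.

\begin{theorem}\label{th:red}
Put $\Delta_n:=2AC^2T^2/\sqrt n$. Then $|v_T^{\hat\pi}-\bar v_T^\pi|\le\Delta_n$ for every policy $\pi$ in $\M_n$, and $\bar v_T\le v_T\le\bar v_T+\Delta_n$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app}.
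\end{proof}

The required $n$ is polynomial in $T/\eps$, so a grid of beliefs for $\M_n$ is still exponentially large. The next section shows that most of this grid is not needed.

\section{Lists of Posterior Distributions}\label{S4}

\subsection{List Schemes}

Consider any MDPII with unobservable states $1,\ldots,n$, a Borel observation space $\Xi$, the action set $\A$, and costs in $[0,1]$. Its belief-MDP has states $x=(z,\xi)$, where $z$ is the belief and $\xi$ is the last observation. Let $\bar c(x,a)$ be the expected one-step cost, $q(d\xi'|x,a)$ the law of the next observation, and $V_t(x)$ the optimal cost over $t$ steps.

A \emph{window} of length $m$ is a sequence $\omega=(a_1,\xi_1,\ldots,a_m,\xi_m)$, and $\omega a\xi$ is its extension by one step. The state reached from $x$ along $\omega$ is $x_\omega=(z_\omega,\xi_m)$, where $z_\omega$ is given by the Bayes formula, and $x_\emptyset=x$. On windows of zero likelihood we put $z_\omega:=\bar z$. By the reduction in \cite{Rh,Yu}, $V_0=0$ and
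\begin{equation}\label{eq:DP}
V_{t+1}(x)=\min_{a\in\A}Q_{t+1}(x,a),\qquad Q_{t+1}(x,a):=\bar c(x,a)+\alpha\int_\Xi V_t(x_{a\xi'})\,q(d\xi'|x,a).
\end{equation}
Since $\A$ is finite, these functions are Borel, and no continuity is needed for the minimum to be attained. The function $V_t(\,\cdot\,,\xi)$ is an infimum of linear functions with coefficients in $[0,t]$. Hence
\begin{equation}\label{eq:Lip}
|V_t(z,\xi)-V_t(z',\xi)|\le t\|z-z'\| .
\end{equation}

\begin{definition}\label{def:scheme}
An \emph{$(h,N,D,\delta)$-scheme} consists of the following Borel objects.
\begin{itemize}
\item[{\rm(a)}] Stochastic kernels $\Lambda(d\xi|\omega,a)$, which do not depend on $x$, and weights $L(x,\omega)\in[0,D]$ such that $L(x,\emptyset)=1$ and, for all $x$, $a$, and all windows $\omega$ of length less than $h$,
\begin{equation}\label{eq:weights}
L(x,\omega)\,q(d\xi|x_\omega,a)=L(x,\omega a\xi)\,\Lambda(d\xi|\omega,a).
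\end{equation}
\item[{\rm(b)}] For windows $\omega$ of length $h$, a list of beliefs $\phi(1,\omega),\ldots,\phi(N,\omega)$, which does not depend on $x$, and labels $\kappa(x,\omega)\in\{1,\ldots,N\}$ such that, for all $x$ and all nonrandomized policies $\pi$,
\begin{equation}\label{eq:list}
\E_x^\pi\big\|z_\omega-\phi(\kappa(x,\omega),\omega)\big\|\le\delta .
\end{equation}
\end{itemize}
The \emph{cost} of the scheme is the number of operations sufficient to draw a point from $\Lambda(\,\cdot\,|\omega,a)$ and to evaluate $x_\omega$, $\bar c$, $L$, $\kappa$, and $\phi$ once.
\end{definition}

For $N=1$, condition (b) says that the filter forgets its initial state. For $N>1$ it allows the filter to remember $\log_2N$ bits about this state.

\subsection{List Schemes for Majorized Kernels}

\begin{theorem}\label{th:list}
Let $k\ge1$ and $h\ge2$ be integers, and let $\zeta\in(0,1]$. The model $\M_n$ has an $(h,N,D,\delta)$-scheme with
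\[
N\le\Big(\frac{3C}\zeta\Big)^k,\qquad D=C^h,\qquad \delta=2C\sqrt n\,\Big(\frac C{k+1}\Big)^{(h-1)/2}+2\zeta kn^{3/2}.
\]
Its cost is polynomial in $n$, $h$, $k$, and $\log(2C/\zeta)$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

The point of Theorem~\ref{th:list} is that $k$ does not have to grow with the accuracy. For $k=\lceil4C\rceil$ the first term of $\delta$ is at least halved each time the window is extended by one step.

\section{Markov Decision Processes with List Schemes}\label{S5}

We first consider a single block of $h$ steps. Let kernels $\Lambda(d\xi|\omega,a)$ be given. Let a Borel function $U$ on windows of length at most $h$ take values in $[0,B]$ and satisfy, for windows shorter than $h$,
\begin{equation}\label{eq:U}
U(\omega)=\min_{a\in\A}\Big\{f(\omega,a)+\alpha\int_\Xi U(\omega a\xi)\,\Lambda(d\xi|\omega,a)\Big\}.
\end{equation}
The \emph{data} of this recursion are the function $f$ and the values of $U$ on windows of length $h$, which we call \emph{leaves}. The following lemma is a version of known multilevel estimators \cite{BJKK,SW}. We prove it because we need an explicit bound and the fact that the sampling does not look at the data.

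\begin{lemma}\label{lm:ML}
For each $l=0,1,\ldots$ there is a random tree with at most $(17A)^{3h}16^l$ nodes, each marked by a window, whose sampling uses only $\Lambda$, and which has the following property. For any data as above, an estimate $\hat U$ with $\E(\hat U-U(\emptyset))^2\le B^24^{-l}$ can be computed from the data at the nodes, in $O(A)$ operations per node.
\end{lemma}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

The next theorem is the main result of this section. Its bound is exponential in the length $h$ of a block, but polynomial in the horizon $T$.

\begin{theorem}\label{th:plan}
Let an MDPII with finitely many unobservable states have an $(h,N,D,\delta)$-scheme of cost $\sigma$, where $\delta\in(0,1]$. There is a randomized algorithm that uses $\sigma N(A^hDT/\delta)^{O(1)}$ operations and, for a given state $x$,
\begin{itemize}
\item[{\rm(i)}] computes, for a given $t\le T$, a number $\hat V\in[0,T]$ with $\E|\hat V-V_t(x)|\le4T^2\delta$;
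\item[{\rm(ii)}] executes a policy whose expected cost over $T$ steps from $x$ is at most $V_T(x)+10AT^3\delta$.
\end{itemize}
\end{theorem}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

\section{Polynomial-Time Algorithms for MDPIIs, Corollaries for POMDPs, and Lower Bounds}\label{S6}

Throughout this section $S:=ACT/\eps$. Note that $S\ge2$.

\begin{theorem}\label{th:main}
An MDPII satisfying Assumption~\ref{AssM} can be solved with accuracy $\eps$ in time
\begin{equation}\label{eq:main}
S^{O(C+\log A)} .
\end{equation}
It can also be solved in time
\begin{equation}\label{eq:main2}
S^{O\left(C\sqrt{\log S}\,+\,\log A/\log\log(4S)\right)},
\end{equation}
which for fixed $C$ and arbitrary $A$ is $\exp(O(\log^2S/\log\log S))$. If $\alpha<1$, both bounds hold for the infinite-horizon problem, with $T$ replaced in $S$ by $\lceil(1-\alpha)^{-1}\log(2/(\eps(1-\alpha)))\rceil$.
\end{theorem}

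\begin{proof}
Fix $\beta\in[4,S^2]$ and put
\[
n:=\lceil(6AC^2T^2/\eps)^2\rceil,\qquad \delta:=\frac{\eps}{30AT^3},\qquad k:=\lceil\beta C\rceil,\qquad \zeta:=\frac{\delta}{4kn^{3/2}} .
\]
Let $h\ge2$ be the least integer with $2C\sqrt n\,\beta^{-(h-1)/2}\le\delta/2$. The numbers $n$, $k$, $1/\delta$, and $1/\zeta$ are $S^{O(1)}$, and $h=O(\log S/\log\beta)$. By Theorem~\ref{th:list}, $\M_n$ has an $(h,N,D,\delta)$-scheme of cost $S^{O(1)}$ with $N=S^{O(\beta C)}$ and $D=S^{O(\log C)}$. The algorithm of Theorem~\ref{th:plan} therefore takes time $S^{O(\beta C+\log A/\log\beta)}$.

We have $\Delta_n\le\eps/3$. The policy $\pi$ of Theorem~\ref{th:plan}(ii) satisfies $\bar v_T^\pi\le\bar v_T+\eps/3$. So Theorem~\ref{th:red} gives $v_T^{\hat\pi}\le v_T+2\eps/3$, and $\hat\pi$ needs only $n$ additional draws per step. To estimate $v_T$, draw $\lceil(3T/\eps)^2\rceil$ independent initial signals $\xi_0$ and average the estimates of $V_T(\bar z,\xi_0)$ from Theorem~\ref{th:plan}(i). The sampling error, the error of these estimates, and $v_T-\bar v_T$ each contribute at most $\eps/3$ to the expected error.

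The choices $\beta=4$ and $\beta=4\sqrt{\log_2S}$ give \eqref{eq:main} and \eqref{eq:main2}. For the infinite horizon, the discounted costs incurred after the stated number of steps add up to at most $\eps/2$. It remains to solve the truncated problem with accuracy $\eps/2$ and to use a fixed action afterwards.
\end{proof}

\begin{remark}\label{rem:bits}
For finite models with rational data the same bounds hold on a randomized Turing machine, up to a factor polynomial in the length of the input. Round the tables in the proof of Theorem~\ref{th:plan} to multiples of $\delta$ after each block; this only changes the constants. Each table entry is computed from the previous table by a formula whose size is bounded by the running time. The remaining computations are products of at most $T$ input matrices and Gram--Schmidt orthogonalizations, which have polynomial bit complexity.
\end{remark}

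Following \cite{FKZ22}, we consider two kinds of POMDPs. Their transition probabilities do not depend on $y$ and have the forms
\[
\mathrm{POMDP}_1:\ \ P_1(dw'|w,a)\,Q_1(dy'|w,a),\qquad\quad
\mathrm{POMDP}_2:\ \ Q_2(dy'|a,w')\,P_2(dw'|w,a).
\]

\begin{corollary}\label{cor:POMDP}
Let $\mu_0(\,\cdot\,|a)$ and $\lambda_0(\,\cdot\,|a)$ be probability measures on $\W$ and $\Y$. The conclusions of Theorem~\ref{th:main} hold
\begin{itemize}
\item[{\rm(a)}] with $C=C_1C_2$ for a $\mathrm{POMDP}_1$ such that $P_1(\,\cdot\,|w,a)\le C_1\mu_0(\,\cdot\,|a)$ and $Q_1(\,\cdot\,|w,a)\le C_2\lambda_0(\,\cdot\,|a)$;
\item[{\rm(b)}] for a $\mathrm{POMDP}_2$ with $P_2(\,\cdot\,|w,a)\le C\mu_0(\,\cdot\,|a)$ and an arbitrary observation kernel $Q_2$.
\end{itemize}
\end{corollary}
\begin{proof}
Assumption~\ref{AssM} holds with $\mu=\mu_0\otimes\lambda_0$ in case (a), and with $\mu(dw,dy|a)=Q_2(dy|a,w)\mu_0(dw|a)$ in case (b).
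\end{proof}

In case (b), $\nu(\,\cdot\,|a,y)$ is the posterior distribution for the prior $\mu_0$ and the single observation $y$, and this is the only inference problem the algorithm takes as solved. Suppose that $Q_2$ has a density bounded by $C'$ with respect to $\lambda_0$. Then $\nu(\,\cdot\,|a,y)$ can be sampled by rejection from $\mu_0$. The expected number of trials is at most $C'$ when $y$ has the law $\lambda$, and at most $CC'$ for the actual observations. So the precision of the sensor enters the expected running time as a factor and not as an exponent.

\begin{remark}\label{rem:ex}
Let $w_{t+1}=f(w_t,a_t)+\eta_t$ in $\R^d$, where $f$ is Borel, $|f|\le r$, and the $\eta_t$ are independent with a density $\varphi$. Corollary~\ref{cor:POMDP}(b) applies whenever the shifts $\varphi(\,\cdot\,-b)$, $|b|\le r$, have a common integrable majorant, and $C$ is its integral. For standard Gaussian noise and fixed $d$ we get $C=O((1+r)^d)$. Two further classes of models can be solved in quasipolynomial time, with constants depending on the model.

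First, let the noise be Gaussian, let $w_0$ be bounded, and let $|f(w,a)|\le\theta|w|+r_0$ with $\theta<1$. With probability at least $1-\eps/T$ all the $|\eta_t|$, $t<T$, are $O(\log^{1/2}S)$, and then so are all the $|f(w_t,a_t)|$ under every policy. Truncating $f$ at this level changes the cost of each policy by at most $\eps$ and gives $C=O(\log^{d/2}S)$.

Second, let $\A=[0,1]^m$, let $P$ be majorized, and let $c$ and $P$ be uniformly Lipschitz in $a$, the latter in total variation. A policy can compute its actions as before and apply the nearest points of a grid with mesh $\rho$. This changes its cost by $O(T^2\rho)$. Hence \eqref{eq:main2} applies with $A=(2T/\eps)^{O(m)}$.
\end{remark}

Theorem~\ref{th:plan} is also useful without majorization. A finite $\mathrm{POMDP}_2$ with $n$ states and an action-independent observation matrix $Q_2$ is called \emph{$\gamma$-observable} if $\|zQ_2-z'Q_2\|\ge\gamma\|z-z'\|$ for all beliefs $z$ and $z'$. The algorithm of \cite{GMR} solves it in time $T(A|\Y|)^{O(\gamma^{-4}\log(nT/\eps))}$. Since observability forces $|\Y|\ge n$, that bound is superpolynomial even for two actions.

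\begin{corollary}\label{cor:obs}
A $\gamma$-observable POMDP given by its matrices can be solved with accuracy $\eps$ in time $|\Y|\,(AnT/\eps)^{O(\gamma^{-4}\log A)}$.
\end{corollary}
\begin{proof}
Put $\delta:=\eps/(10AT^3)$. We use \cite[Theorem~4.1]{GMR} in the following form. There is an absolute constant $c_0$ such that, if $m\ge c_0\gamma^{-4}\log(n/\delta)$, then for every prior and every policy the belief after $m+1$ steps is within $\delta$, in expected $\ell^1$ distance, of the belief computed from the uniform prior and the last $m$ pairs of actions and observations. This is Definition~\ref{def:scheme}(b) with $N=1$ and $h=m+1$.

Let $\Lambda(\,\cdot\,|\omega,a)$ be the conditional law of the next observation when the window starts from $\bar z$. Let $L(x,\omega)$ be the ratio of the likelihoods of $\omega$ under $z$ and under $\bar z$, with $0/0:=0$. Then \eqref{eq:weights} holds, and $L\le n$ because $z\le n\bar z$. The cost of this scheme is $|\Y|(nh)^{O(1)}$. Apply Theorem~\ref{th:plan}.
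\end{proof}

We turn to lower bounds. The randomized Exponential Time Hypothesis states that, for some $\eta>0$, no bounded-error randomized algorithm decides 3-SAT with $m$ variables in time $O(2^{\eta m})$. By \cite{IPZ}, it excludes time $2^{o(m)}$ for formulas with at most $m$ variables and $m$ clauses, and also for the vertex cover problem on graphs with $m$ edges. A \emph{controller with $M$ states} has a memory $b_t\in\{1,\ldots,M\}$ and draws $(a_t,b_{t+1})$ from a stochastic kernel given $(t,b_t,y_t)$.

\begin{theorem}\label{th:lower}
Let $\alpha=1$. In {\rm(i)} and {\rm(ii)} assume the randomized Exponential Time Hypothesis, and consider randomized Turing machines that estimate $v_T$ with expected error at most $\eps$ for finite models given by rational tables.
\begin{itemize}
\item[{\rm(i)}] No such machine runs in time $S^{O(1)+o(C/\log C)}$, even if it is allowed an additional factor polynomial in the length of the input.
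\item[{\rm(ii)}] With the same allowance, no such machine runs in time $\exp(o(\log^2S/\log\log S))$ on all models with $C=2$.
\item[{\rm(iii)}] There is a sequence of models with $A=C=2$, with horizons and accuracies such that $S\to\infty$, for which every $\eps$-optimal controller has $\exp(\Omega(\log^2S/\log\log S))$ states.
\end{itemize}
\end{theorem}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

By (i), the dependence on $C$ in the exponent of \eqref{eq:main} is optimal up to a logarithmic factor. By (ii), the bound $\exp(O(\log^2S/\log\log S))$ in Theorem~\ref{th:main} is optimal up to the constant in the exponent. All finite models are semi-uniform Feller, so this property alone cannot give a polynomial bound.

\appendix

\section{Proofs of Theorems~\ref{th:red}, \ref{th:list}, \ref{th:plan}, \ref{th:lower}, and Lemma~\ref{lm:ML}}\label{app}

\begin{proof}[Proof of Theorem~\ref{th:red}]
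By conditioning on the random numbers used by $\pi$, we may assume that it is given by kernels $\pi_t$ on histories. For $\tau=0,\ldots,T$ consider the experiment in which the original system is controlled by $\pi$, the signals at epochs $t<\tau$ are planted, and the other signals are unplanted. Let $J_\tau$ be its expected cost. Then $J_0=v_T^{\hat\pi}$ and $J_T=\bar v_T^\pi$.

Fix $\tau<T$. Experiments $\tau$ and $\tau+1$ have the same law up to and including the choice of $a_{\tau-1}$. We condition on this part of the trajectory, with its hidden states, and omit it from the notation. Put
\[
f(w,y):=p(w,y|w_{\tau-1},y_{\tau-1},a_{\tau-1}),\qquad\nu_y:=\nu(\,\cdot\,|a_{\tau-1},y),
\]
and let $\xi=(y,w^1,\ldots,w^n)$ have the law $\Lambda(\,\cdot\,|a_{\tau-1})$. For $\tau=0$ take $f:=1$, $y:=y_0$, and $\nu_y:=z_0$. In both cases the points $w^i$ are independent with the law $\nu_y$, given $y$. Let $\nu_\xi$ be their empirical measure.

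The joint law of $(\xi_\tau,w_\tau)$ is obtained by integrating $f(w,y)m(dw)$ against the law of $\xi$, where $m=\nu_y$ in experiment $\tau$ and $m=\nu_\xi$ in experiment $\tau+1$. Let $G(\xi,a,w',y')\in[0,T]$ be the expected cost from epoch $\tau+1$ on, discounted to that epoch, given $\xi_\tau=\xi$, $a_\tau=a$, and $(w_{\tau+1},y_{\tau+1})=(w',y')$. This function is the same in the two experiments, and additional conditioning on $w_\tau$ does not change it. The expected cost from epoch $\tau$ on is therefore $\alpha^\tau$ times
\begin{multline*}
\E\sum_{a\in\A}\pi_\tau(a|\xi)\bigg[\int_\W f(w,y)c(w,y,a)\,m(dw)\\
+\alpha\int_{\W\times\Y}G(\xi,a,w',y')\Big(\int_\W f(w,y)\,p(w',y'|w,y,a)\,m(dw)\Big)\mu(dw',dy'|a)\bigg].
\end{multline*}
For fixed $y$, $a$, $w'$, and $y'$, the two functions integrated against $m$ do not depend on $w^1,\ldots,w^n$, and they are bounded by $C$ and $C^2$. Replacing $\nu_y$ by $\nu_\xi$ changes these integrals by at most $C/\sqrt n$ and $C^2/\sqrt n$ in expected absolute value. Using $\pi_\tau(a|\xi)\le1$ and $G\le T$, we obtain
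\[
|J_{\tau+1}-J_\tau|\le A(C+TC^2)/\sqrt n\le2AC^2T/\sqrt n .
\]
Summation over $\tau$ proves the first statement, and it implies $v_T\le\bar v_T+\Delta_n$. Finally, a policy for the original model is a policy for $\M_n$ that ignores the points $w^i$, and it has the same cost there. Hence $\bar v_T\le v_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:list}]
For $x=(z,\xi_0)$ and $\omega=(a_1,\xi_1,\ldots,a_m,\xi_m)$ write $K_j:=K(\xi_{j-1},a_j,\xi_j)$. Then $z_\omega=[zK_1\cdots K_m]$. Take $\Lambda(\,\cdot\,|\omega,a):=\Lambda(\,\cdot\,|a)$ and $L(x,\omega):=\|zK_1\cdots K_m\|$. Equality \eqref{eq:weights} is the Bayes formula, and $L\le C^h$ because the row sums of each $K_j$ are at most $C$.

\emph{The list.} Let $\omega$ have length $h$. The matrix $\Pi:=K_2\cdots K_h$ depends on $\omega$ and not on $x$. Apply Gram--Schmidt orthogonalization with pivoting \cite{BuG} to its rows $\Pi_1,\ldots,\Pi_n$. That is, for $l=1,\ldots,k+1$ let $g_l$ be the longest of the projections of the rows on the orthogonal complement of $g_1,\ldots,g_{l-1}$, with ties resolved by the least index. Then $|g_1|\ge\cdots\ge|g_{k+1}|$, and
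\[
\Pi_i=\sum_{l=1}^k\theta_{il}\,g_l+r_i,\qquad|\theta_{il}|\le1,\quad|r_i|\le|g_{k+1}|,
\]
where $\theta_{il}:=0$ if $g_l=0$. Both inequalities follow from the choice of the longest projection. Since $\|zK_1\|\le C$, the vector $u:=zK_1\Pi$ has the form
\[
u=\sum_{l=1}^k\theta_lg_l+r,\qquad|\theta_l|\le C,\quad|r|\le C|g_{k+1}| .
\]
Round each $\theta_l$ toward zero to a multiple $\tilde\theta_l$ of $\zeta$. The label $\kappa(x,\omega)$ is the vector $(\tilde\theta_1,\ldots,\tilde\theta_k)$, which has at most $(3C/\zeta)^k$ possible values. The belief with this label is $[\tilde u]$, where $\tilde u:=\sum_l\tilde\theta_lg_l$. It depends only on the label and on $\omega$. Rounding can be done by binary search, so the cost is as stated. Moreover,
\begin{equation}\label{eq:err}
\|u-\tilde u\|\le\sqrt n\,\big(C|g_{k+1}|+\zeta k|g_1|\big).
\end{equation}

\emph{The error.} Fix $x$ and a nonrandomized policy $\pi$. Let $\E_\Lambda$ denote the expectation when the actions are chosen by $\pi$ and each $\xi_j$ is drawn from $\Lambda(\,\cdot\,|a_j)$. By \eqref{eq:weights} and \eqref{eq:norm}, the left-hand side of \eqref{eq:list} is at most $2\E_\Lambda\|u-\tilde u\|$. By \eqref{eq:K}, each row sum of $K_j$ has conditional expectation one given the preceding steps. Hence $\E_\Lambda\|\Pi_i\|=1$ for each $i$, and
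\begin{equation}\label{eq:g1}
\E_\Lambda|g_1|\le\sum_{i=1}^n\E_\Lambda\|\Pi_i\|=n .
\end{equation}

Suppose that $g_{k+1}\ne0$. Then $|g_1|\cdots|g_{k+1}|$ is the volume of the parallelepiped spanned by $k+1$ distinct rows of $\Pi$, which is the image under $\Pi$ of a $(k+1)$-dimensional unit cube. A matrix $K$ multiplies $(k+1)$-dimensional volumes by at most the product of its $k+1$ largest singular values. By the inequality of arithmetic and geometric means, this product is at most $(\|K\|_F^2/(k+1))^{(k+1)/2}$, where $\|K\|_F^2:=\sum_{i,i'}K_{ii'}^2$. Since $g_{k+1}$ is the shortest of the vectors $g_l$,
\[
|g_{k+1}|\le\prod_{j=2}^h\frac{\|K_j\|_F}{\sqrt{k+1}} .
\]
This inequality is trivial if $g_{k+1}=0$. By \eqref{eq:K}, $\|K_j\|_F^2\le\frac Cn\sum_{i,i'}(K_j)_{ii'}$, and the right-hand side has conditional expectation $C$. So the conditional expectation of $\|K_j\|_F$ is at most $\sqrt C$. Conditioning successively for $j=h,\ldots,2$ gives
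\begin{equation}\label{eq:gk}
\E_\Lambda|g_{k+1}|\le\Big(\frac C{k+1}\Big)^{(h-1)/2}.
\end{equation}
Inequalities \eqref{eq:err}--\eqref{eq:gk} yield \eqref{eq:list} with the stated $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:ML}]
Let $b$ be the least integer with $4^b\ge2A$, so that $4^b<8A$. We define randomized estimates $\hat U_l(\omega)$ by backward induction on the length of $\omega$. Put $\hat U_0:=0$, and put $\hat U_l:=U$ at the leaves for $l\ge1$. For a shorter window and $l\ge1$, let $l':=l+b$ and $m_i:=18\cdot8^{l'-i}$. For each $a$ draw independent points $\xi_{i,j}$ from $\Lambda(\,\cdot\,|\omega,a)$, and put
\[
\hat Q(a):=f(\omega,a)+\alpha\sum_{i=1}^{l'}\frac1{m_i}\sum_{j=1}^{m_i}\Big(\hat U_i(\omega a\xi_{i,j})-\hat U_{i-1}(\omega a\xi_{i,j})\Big),\qquad\hat U_l(\omega):=\min_{a\in\A}\hat Q(a).
\]
All recursive calls use fresh randomness. The tree in the lemma is the tree of calls made by $\hat U:=\hat U_l(\emptyset)$. Its shape is deterministic, and its windows are drawn without reference to the data.

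We claim that $\E(\hat U_l(\omega)-U(\omega))^2\le B^24^{-l}$ for all $l$ and $\omega$. This holds for $l=0$ and at the leaves. Assume it for all levels at the extensions of $\omega$, and let $Q(a)$ be the expression in braces in \eqref{eq:U}. The expectation of the sum in $\hat Q(a)$ telescopes, so $|\E\hat Q(a)-Q(a)|\le B2^{-l'}$. The differences in this sum are independent, and those of level $i$ have $L^2$ norm at most $3B2^{-i}$. Therefore
\[
\E(\hat Q(a)-Q(a))^2\le B^24^{-l'}+\sum_{i=1}^{l'}\frac{9B^24^{-i}}{18\cdot8^{l'-i}}\le2B^24^{-l'}\le\frac{B^24^{-l}}A .
\]
The squared difference of two minima is at most the sum of the squared differences of their terms. This proves the claim.

It remains to count the calls. Suppose that a call of level $i$ at any extension of $\omega$ generates at most $s16^i$ calls including itself, where $s\ge1$. Then $\hat U_l(\omega)$ generates at most
\[
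1+A\sum_{i=1}^{l'}2m_is16^i\le1+72As16^{l'}\le1+4608A^3s16^l\le(17A)^3s16^l
\]
calls. At the leaves $s=1$, and the bound follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:plan}]
(i) Let $t\ge1$. Divide the $t$ steps into $J\le T$ blocks, numbered backward from the end of the horizon. Block $1$ has length at most $h$, and the other blocks have length $h$. Let $t_j$ be the total length of blocks $1,\ldots,j$. For a window $\omega$ of length $h$ with the last observation $\xi_h$, put $\Gamma(x,\omega):=(\phi(\kappa(x,\omega),\omega),\xi_h)$.

\emph{The estimates.} Put $B:=2DT$ and $R:=\lceil8(T+1)\log(A^h/\delta)\rceil$, and let $l$ be the least integer with $B2^{-l}\le\delta/2$. For each block draw $R$ trees as in Lemma~\ref{lm:ML}, with depth equal to the length of the block. All trees are independent. We define random functions $F_j$ on the whole state space, with values in $[0,T]$, such that $F_j$ depends only on the trees of blocks $1,\ldots,j$.

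Let $j\ge2$, and let $F_{j-1}$ be defined. For a state $x$ consider the recursion \eqref{eq:U} with the data
\[
f(\omega,a):=L(x,\omega)\,\bar c(x_\omega,a),\qquad U(\omega):=L(x,\omega)\,F_{j-1}(\Gamma(x,\omega))\quad\text{at the leaves}.
\]
By \eqref{eq:weights} and backward induction, $U(\omega)$ is $L(x,\omega)$ times the optimal remaining cost after $\omega$ in the $h$-step problem with the terminal cost $F_{j-1}(\Gamma(x,\,\cdot\,))$. Thus $0\le U\le B$, and $U(\emptyset)$ equals
\[
G_j(x):=\min_\pi\E_x^\pi\Big[\sum_{m=0}^{h-1}\alpha^m\bar c(x_m,a_{m+1})+\alpha^hF_{j-1}(\Gamma(x,\omega))\Big],
\]
where $x_m$ is the state after $m$ steps and $\pi$ ranges over nonrandomized policies. For $j=1$ use zero values at the leaves, so that $G_1=V_{t_1}$. The $R$ trees of block $j$ give $R$ estimates of $G_j(x)$. Let $F_j(x)$ be their median, projected on $[0,T]$. The same trees are used for all $x$, and $F_j$ is jointly Borel in $x$ and the trees. The output is $\hat V:=F_J(x)$.

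\emph{Running time.} To evaluate $F_j$ at any state, one needs $F_{j-1}$ only at the states $(\phi(i,\omega),\xi_h)$, where $i\le N$ and $\omega$ is a leaf of one of the trees of block $j$. This set of states does not depend on the state at which $F_j$ is evaluated. Each tree has at most $s:=(17A)^{3h}(8DT/\delta)^4$ nodes, so the set has at most $NRs$ elements. The algorithm tabulates $F_1,\ldots,F_{J-1}$ successively on these sets, indexing the entries by the leaf and the label, and then evaluates $F_J(x)$. One evaluation takes $O(ARs\sigma+R^2)$ operations. The total is $\sigma N(A^hDT/\delta)^{O(1)}$.

\emph{Error.} Call a state $x$ \emph{$j$-bad} if $|F_j(x)-V_{t_j}(x)|>3jT\delta$. Let $p_j$ be the supremum over $x$ of the probability that $x$ is $j$-bad. Fix $x$ and condition on the trees of blocks $1,\ldots,j-1$. By Lemma~\ref{lm:ML} and Chebyshev's inequality, each of the $R$ independent estimates differs from $G_j(x)$ by more than $\delta$ with probability at most $1/4$. By Hoeffding's inequality, their median does so with probability at most $e^{-R/8}$. In particular, $p_1\le e^{-R/8}$.

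Let $j\ge2$. With the earlier trees fixed, start the belief-MDP at $x$ and choose $h$ actions independently and uniformly. Let $b(x)$ be $A^h$ times the probability that $\Gamma(x,\omega)$ is $(j-1)$-bad. Under any nonrandomized policy the probability of this event is at most $b(x)$. The law of $\Gamma(x,\omega)$ under uniform actions does not depend on the trees, so Fubini's theorem gives $\E b(x)\le A^hp_{j-1}$. Hence $b(x)\le\delta$ outside an event of probability at most $A^hp_{j-1}/\delta$. If $b(x)\le\delta$, then \eqref{eq:DP}, \eqref{eq:Lip}, and \eqref{eq:list} imply
\[
|G_j(x)-V_{t_j}(x)|\le\sup_\pi\E_x^\pi\big|F_{j-1}(\Gamma(x,\omega))-V_{t_{j-1}}(x_\omega)\big|\le3(j-1)T\delta+T\delta+T\delta .
\]
The three terms come from the states that are not bad, from the bad states, and from the replacement of $x_\omega$ by $\Gamma(x,\omega)$. If the median is also within $\delta$ of $G_j(x)$, then $x$ is not $j$-bad, because projection on $[0,T]$ does not increase the distance to $V_{t_j}(x)$. Therefore
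\[
p_j\le e^{-R/8}+(A^h/\delta)\,p_{j-1}.
\]
Since $A^h/\delta\ge2$, we get $p_J\le e^{-R/8}(A^h/\delta)^T\le\delta$. Thus $\E|\hat V-V_t(x)|\le3T^2\delta+T\delta\le4T^2\delta$.

(ii) The controller keeps the exact state $x_t$ of the belief-MDP. At epoch $t$ and for each $a$, it draws $\lceil(D/\delta)^2\rceil$ independent points $\xi$ from $\Lambda(\,\cdot\,|\emptyset,a)$. It estimates $V_{T-t-1}((x_t)_{a\xi})$ for each of them by a fresh run of (i), multiplies the results by $L(x_t,a\xi)$, and takes the average. Substituting this average for the integral in \eqref{eq:DP} gives an estimate of $Q_{T-t}(x_t,a)$. By \eqref{eq:weights}, the weights have mean one, and the expected absolute error is at most $4T^2\delta+T\delta\le5T^2\delta$.

The controller chooses an action $a_t$ with the least estimate. Then $Q_{T-t}(x_t,a_t)-V_{T-t}(x_t)$ is at most twice the largest of the $A$ errors, so its conditional expectation is at most $10AT^2\delta$. By \eqref{eq:DP}, the expected cost of this policy exceeds $V_T(x)$ by
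\[
\sum_{t=0}^{T-1}\alpha^t\,\E\big[Q_{T-t}(x_t,a_t)-V_{T-t}(x_t)\big]\le10AT^3\delta .
\]
The number of runs of (i) is $AT\lceil(D/\delta)^2\rceil$, which does not change the form of the time bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
In all three constructions $P$ does not depend on $y$. In (i) and (ii) the set $\Y$ is a single point, so the optimal value is attained by a fixed sequence of actions. By Markov's inequality, an estimate with expected error $\eps$ distinguishes two cases whose values differ by at least $10\eps$ with probability at least $4/5$.

(i) Take a graph with $m$ edges and no isolated vertices, and an integer $k\le m$. The hidden states are the edges and two further states, \emph{covered} and \emph{done}. The initial state is a uniformly random edge. The actions are the vertices and an action \emph{test}. A vertex sends the edges incident to it to \emph{covered} and leaves the other states unchanged. The action \emph{test} sends every state to \emph{done}. All costs are $1$, except that \emph{test} costs $0$ in the state \emph{covered}.

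For $T=k+1$, the number $T-v_T$ is the largest fraction of edges covered by at most $k$ vertices. So an estimate with $\eps=1/(10m)$ decides whether there is a vertex cover of size $k$. Assumption~\ref{AssM} holds with $C=m+2$, and both $S$ and the length of the input are $m^{O(1)}$. The running time in (i) would therefore be $2^{o(m)}$.

For (ii) and (iii) we use the following \emph{killing} construction. Given a model with $n$ hidden states and a kernel $P^0$, add an absorbing state $\dagger$ with zero cost, fix a point $y_\dagger\in\Y$, and put
\[
P(\,\cdot\,|w,a):=\frac1nP^0(\,\cdot\,|w,a)+\Big(1-\frac1n\Big)\delta_{(\dagger,y_\dagger)},\qquad w\ne\dagger,
\]
where $\delta_{(\dagger,y_\dagger)}$ is the Dirac measure. The new kernel is majorized by $\delta_{(\dagger,y_\dagger)}+\frac1n\sum_wP^0(\,\cdot\,|w,a)$, so $C=2$. Under every policy the expected cost at epoch $t$ is multiplied by $n^{-t}$.

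(ii) We use the reduction for unobserved processes from \cite{PT}, with the variables grouped as in \cite{GMR}. Take a 3-CNF formula with $m$ clauses and at most $m$ variables. Split the variables into $h:=\lceil\sqrt{m/\log m}\,\rceil$ groups of size at most $\lceil m/h\rceil$. An action is a string of $\lceil m/h\rceil$ bits, and the action at epoch $t<h$ assigns values to group $t+1$. The hidden state consists of a uniformly random clause, the epoch, and a bit recording whether this clause has been satisfied. So $n=2m(h+1)$. The only nonzero cost is $1$, paid at epoch $h$ if the clause is not satisfied, and $T=h+1$.

After killing, $v_T=0$ if the formula is satisfiable, and $v_T\ge n^{-h}/m$ otherwise. Take $\eps:=n^{-h}/(10m)$. Then $\log S=O(m/h+h\log m)=O(\sqrt{m\log m})$, so $\log^2S/\log\log S=O(m)$. The tables have size $2^{o(m)}$. The running time in (ii) would therefore be $2^{o(m)}$.

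(iii) Fix $h\ge2$, and let $T=h+2$ and $\Y=[0,1]\times\{0,\ldots,h\}$. The hidden state consists of the epoch, a constant index $I$ uniform on $\{1,\ldots,h\}$, and two bits $s$ and $s'$, which are initially zero. So $n=4h(h+2)$. Let $u_1,\ldots,u_{h+1}$ be independent of $I$ and of each other, and uniform on $[0,1]$. At epochs $t=1,\ldots,h$ the observation is $(u_t,0)$, and at epoch $t=I$ the bit $s$ is set to $1$ with probability $u_t$. At epoch $h+1$ the observation is $(u_{h+1},I)$, and $s'$ is set to $1$ with probability $u_{h+1}$. The two actions do not affect the dynamics. They cost $s$ and $s'$ at epoch $h+1$, and nothing before. Put $\psi(u):=\E\min\{u,u_{h+1}\}=u-u^2/2$. Before killing, the optimal value is $\E\psi(u_I)$.

Consider a controller with $M$ states. Its memory $b_{h+1}$ and the vector $\mathbf u:=(u_1,\ldots,u_h)$ are jointly independent of $(I,u_{h+1})$. Put $\hat{\mathbf u}:=\E[\mathbf u\,|\,b_{h+1}]$. The cost of the controller is at least $\E\psi(\hat u_I)$, which exceeds the optimal value by $\E|\mathbf u-\hat{\mathbf u}|^2/(2h)$. The vector $\hat{\mathbf u}$ takes at most $M$ values, and a ball of radius $\rho\sqrt h$ in $\R^h$ has volume at most $(5\rho)^h$. For $\rho:=M^{-1/h}/10$ it follows that $|\mathbf u-\hat{\mathbf u}|>\rho\sqrt h$ with probability at least $1/2$. So the excess cost is at least $M^{-2/h}/400$, and after killing it is at least $n^{-(h+1)}M^{-2/h}/400$.

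For $\eps:=n^{-2(h+1)}/400$, an $\eps$-optimal controller must therefore have $M\ge n^{h(h+1)/2}$ states. Since $\log S=\Theta(h\log h)$, this gives $\log M=\Omega(h^2\log h)=\Omega(\log^2S/\log\log S)$.
\end{proof}

\end{document}
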